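\documentclass[12pt, notitlepage]{article}
\usepackage{amsmath,amssymb,amsthm,array}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\KK}{\mathsf K}
\newcommand{\KGL}{\mathsf{KGL}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\SO}{\mathbf{SO}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\Spin}{\mathbf{Spin}}
\newcommand{\PGO}{\mathbf{PGO}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\ind}{ind}
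\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\pf}{pf}
\DeclareMathOperator{\Tr}{Tr}

\title{Hermitian forms and R-equivalence over fields of cohomological dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify hermitian forms over division algebras with involution of the first kind, of any index, over every field $F$ with $\operatorname{char}F\neq2$ and $\cd_2(F)\le 3$. We also prove Suslin's conjecture on the Rost kernel for algebras of exponent $2$ over $F$. We deduce a cohomological formula for $G(F)/R$ when $G$ is an adjoint group of type $D_{2m}$ given by a form of even rank. Over the function field of a curve over a totally imaginary number field, $G(F)/R$ is finite for all adjoint classical groups of type $D_{2m}$.
\end{abstract}

\section{Introduction}

Let $F$ be a field of characteristic different from $2$ with $\cd_2(F)\le 3$. When $F$ is the function field of a $p$-adic curve, $p\ne2$, Preeti and Soman (\cite{PS1}, \cite{PS2}) proved that $G(F)/R$ is trivial for several families of adjoint classical groups $G$. They left open the groups of type ${}^1D_n$ with non-trivial Clifford invariant. Archita and Becher \cite{AB} extended their results to fields of $u$-invariant at most $8$, and asked whether $I^4F=0$ forces $G(F)/R=(1)$ in types $C_n$ and ${}^1D_n$.

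Behind these questions lies the classification of hermitian forms. In cohomological dimension $2$ it is due to Bayer-Fluckiger and Parimala \cite{BP1}. In dimension $3$, classifications by invariants of low degree have been obtained for quaternion algebras and for special fields such as function fields of $p$-adic curves (\cite{Be}, \cite{Pr}, \cite{Hu}; see also \cite{HL}). Over a general field of dimension $3$ there is no bound on the $u$-invariant or on the index of an algebra of exponent $2$. We prove the following three theorems for every such $F$.

\begin{theorem}\label{A}
Let $(A,\sigma)$ be a central simple $F$-algebra with an involution of the first kind.
\begin{enumerate}
\item If $\sigma$ is symplectic, then $H^1(F,\Sp(A,\sigma))\to H^1(F,\SL_1(A))$ is injective.
\item Let $\sigma$ be orthogonal and $\deg A\ge5$. Suppose that $\xi\in H^1(F,\Spin(A,\sigma))$ has trivial image in $H^1(F,\SL_1(A))$ and has Rost invariant in $F^*\cup[A]$. Then $\xi$ has trivial image in $H^1(F,\SO(A,\sigma))$.
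\end{enumerate}
\end{theorem}

In the language of \S\ref{inv}, forms of symplectic type are classified by rank and Pfaffian. An oriented form of orthogonal type is hyperbolic as soon as its Pfaffian, Clifford invariant and Rost invariant vanish.

\begin{theorem}\label{B}
For every central simple $F$-algebra $A$ of exponent $2$,
\[
\{\lambda\in F^*:(\lambda)\cup[A]=0\}=F^{*2}\cdot\Nrd(A^*).
\]
\end{theorem}

We say that $F$ \emph{satisfies} (S) if, for each finite extension $E/F$, every element of $H^3(E,\Z/2)$ is a symbol.

\begin{theorem}\label{C}
Let $(A,\sigma)$ be a central simple $F$-algebra of degree $4m\ge8$ with an orthogonal involution. Let $C$ be its Clifford algebra and $Z$ the center of $C$. Assume that the associated hermitian form has even rank, or that $F$ satisfies {\rm(S)}. Then $\PGO_+(A,\sigma)(F)/R$ is isomorphic to the homology of the complex
\[
F^*\xrightarrow{\ \lambda\mapsto(\lambda)\cup[C]\ }Z^*\cup[C]\xrightarrow{\ \cor\ }H^3(F,\Z/2)\big/\big(F^*\cup[A]\big).
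\]
In particular $\PGO_+(q)(F)/R=(1)$ for every quadratic form $q\in I^2F$.
\end{theorem}

\begin{remark}
The Pfaffian takes values in $F^*/\Nrd(A^*)$. It cannot be replaced by its image in $H^3$, by an example of Merkurjev with a biquaternion algebra (\S5, \cite{CTPS}). The equality in Theorem \ref{B} was conjectured by Suslin over all fields, and Merkurjev \cite{M2} disproved it in that generality. Hu and Wu \cite{HW} conjectured it in dimension $3$, and proved it for henselian discretely valued fields with residue field of dimension at most $2$ and characteristic $\ne2$.
\end{remark}

Theorem \ref{C} describes the groups of type ${}^1D_n$ left open in \cite{PS2}. It answers the question of \cite{AB} positively for quadratic forms when $\cd_2(F)\le3$, and negatively in general (Example \ref{ex}). It also bears on the problem of whether $G(F)/R$ is finite over finitely generated fields.

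\begin{corollary}\label{D}
Let $F$ be the function field of a curve over a totally imaginary number field or over a $p$-adic field, or of a surface over a finite field of odd characteristic. Then $G(F)/R$ is finite if $G$ is adjoint of type ${}^1D_{2m}$ or ${}^2D_{2m}$, $m\ge 2$, or adjoint of type ${}^2A_n$ and given by a hermitian form of even rank.
\end{corollary}

The proofs of Theorems \ref{A} and \ref{B} do not use induction on the index. The Witt groups of a division algebra $D$ are the homotopy groups of the Tate spectrum of $K(D)$, and we filter $K(D)$ by the twisted motivic complexes of Kahn and Levine \cite{KL}. In dimension $3$ the weights $\geq2$ are given by Galois cohomology. The remaining weight $1$ is then determined by the vanishing of the Witt groups in odd degrees. The idea of computing Witt groups from the slices of $K$-theory is that of R\"ondigs and {\O}stv{\ae}r (\cite{RO}, \cite{RSO}), who treat $D=F$.

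We do not classify forms of unitary type, and we do not treat Suslin's conjecture in exponent greater than $2$. The table shows where matters now stand for adjoint groups over $F$.

\begin{center}
\begin{tabular}{|c|p{10cm}|}
\hline
{\bf Type of $G$} & $G(F)/R$\\ \hline\hline
${}^2A_n$ & A subgroup of $H^3(F,\Z/2)$ in even rank, for any index (Proposition \ref{unitary}).\\ \hline
$C_n$ & Trivial in even rank, and under (S) for $n$ even (Corollary \ref{hyp}; see \cite{PS2}, \cite{AB} for earlier cases). Trivial for $n$ odd \cite{M1}.\\ \hline
$D_{2m}$ & Computed in even rank, and in all ranks under (S) (Theorem \ref{C}).\\ \hline
$D_{2m+1}$ & Trivial for quadratic forms of trivial discriminant (Theorem \ref{C}). Non-split algebras are not treated here.\\ \hline
\end{tabular}
\end{center}

\section{Preliminaries}

\subsection{Notation and conventions}

All fields have characteristic $\ne2$, and $\cd_2(F)\le3$ throughout. We write $H^n(F)=H^n(F,\Z/2)$ and regard $H^3(F)$ as a subgroup of $H^3(F,\Q/\Z(2))$. For a class $\alpha$ we put $F^*\cup\alpha=\{(\lambda)\cup\alpha:\lambda\in F^*\}$. The Milnor conjectures are used freely. In particular $e_n:I^nF/I^{n+1}F\to H^n(F)$ is bijective and $I^4F=0$.

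The letter $D$ denotes a central division $F$-algebra with a fixed orthogonal involution. Hermitian forms over $D$ are of orthogonal type and skew-hermitian forms are of symplectic type. Their Witt groups are $W^+(D)$ and $W^-(D)$. Our general reference is \cite{KMRT}.

\subsection{Invariants of hermitian forms}\label{inv}

Let $h$ be a form with adjoint involution $(A,\sigma)$. Any other form on the same module is $h_s=h(s\,\cdot,\cdot)$ for a $\sigma$-symmetric $s\in A^*$.

\begin{enumerate}
\item If $\sigma$ is symplectic, the map in Theorem \ref{A}(1) sends $h_s$ to the class of the Pfaffian norm $\operatorname{Nrp}_\sigma(s)$ in $F^*/\Nrd(A^*)$.

\item Let $h$ be hyperbolic of orthogonal type. An \emph{oriented form} is an element $\xi\in H^1(F,\SO(h))$. It is given by a pair $(s,\nu)$ with $\Nrd(s)=\nu^2$, up to $(s,\nu)\sim(\sigma(g)sg,\Nrd(g)\nu)$ (\S29.D, \cite{KMRT}). Its \emph{Pfaffian} $\pf(\xi)$ is its image $\nu$ in $H^1(F,\SL_1(A))=F^*/\Nrd(D^*)$.

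\item The \emph{Clifford invariant} $c(\xi)\in H^2(F)$ is the obstruction to lifting $\xi$ to $\Spin(h)$. A form of even rank and trivial discriminant has the orientations $(s,\nu)$ and $(s,-\nu)$. Their Clifford invariants differ by $[D]$ (\S2, \cite{BP1}).

\item If $c(\xi)=0$, the Rost invariant of a lift of $\xi$ gives a class
\[
R(\xi)\in H^3(F,\Q/\Z(2))/(F^*\cup[D]).
\]
It depends only on the Witt class of the underlying form (\S3, \cite{BP2}).
\end{enumerate}
The invariants $\pf$, $c$ and $R$ are additive for orthogonal sums.

\subsection{Multipliers of similitudes}

Let $(A,\sigma)$ be an algebra with involution, with center $K$ and $K^\sigma=F$. We write $G_+(A,\sigma)\subset F^*$ for the group of multipliers of similitudes, taken proper in the orthogonal case. We put $NK^*=\{\sigma(z)z:z\in K^*\}$. The group $\Hyp(A,\sigma)$ is generated by the norms from the finite extensions of $F$ over which $\sigma$ becomes hyperbolic.

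\subsection{Spectra with involution}\label{spectra}

For a spectrum $X$ with an action of the group $C_2$ of order $2$, let $X^h$ be its homotopy fixed points and $X^t$ its Tate spectrum. If $X$ is bounded below, then $X^t$ is unchanged by $2$-completion of $X$. It also commutes with limits of towers whose layers have connectivity tending to infinity (\S I.2, \cite{NS}). We write $S^{\sgn}$ for the sphere of the sign representation, so that $(X\otimes S^{\sgn})^t\simeq X^t$.

Duality gives a $C_2$-action on the $K$-theory spectrum $K(D)$. Shifting the duality by $j$ tensors this action with $S^{j-j\,\sgn}$, and a shift by $\pm2$ exchanges hermitian and skew-hermitian forms. There is a natural map $L(D)\to K(D)^t$, where $\pi_nL(D)$ is $W^+(D),\,0,\,W^-(D),\,0$ for $n\equiv0,1,2,3\pmod4$ (see \cite{Sc}).

A form $h$ on a module $V$ makes $[V]$ a homotopy fixed point. In the Picard groupoid $\tau_{\le1}K(D)$ such a structure is just the isomorphism $[V]\to[V^*]$ defined by $h$. So the structures defined there by $h$ and $h_s$ differ by the class of $s$ in $K_1(D)$.

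\section{Some known results}

We begin with three results on classical groups.

\begin{theorem}[Theorem 1, \cite{M1}]\label{Mer}
If $G$ is the adjoint group of $(A,\sigma)$, then $G(F)/R\simeq G_+(A,\sigma)/(NK^*\cdot\Hyp(A,\sigma))$.
\end{theorem}

\begin{theorem}[\S4, \cite{BP1}; see also \cite{LT}]\label{BP}
Over a perfect field of cohomological dimension $\le2$, a hermitian form of even rank is hyperbolic in each of the following cases: it is of symplectic type; it is of unitary type with trivial discriminant; it is of orthogonal type with trivial discriminant and one component of its Clifford algebra is split.
\end{theorem}

\begin{theorem}[\cite{MPT}]\label{center}
Let $(A,\sigma)$ be orthogonal of degree $4m\geq 8$, with Clifford algebra $C$ of center $Z$. For one of the two natural identifications of the center of $\Spin(A,\sigma)$ with $R_{Z/F}(\mu_2)$, the torsor defined by $z\in Z^*/Z^{*2}$ has Rost invariant $\cor_{Z/F}((z)\cup[C])$.
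\end{theorem}

The next result is the solution of the homotopy limit problem.

\begin{theorem}[\cite{BKSO} and \S7, \cite{Sc}]\label{HLP}
For every smooth variety $X$ over a field of finite cohomological $2$-dimension, $L(X)\to K(X)^t$ is an equivalence.
\end{theorem}

Let $\Z_D\subset\Z$ be the sheaf with transfers whose value on a field $E$ is $\ind(D_E)\Z$. Put $\Z_D(w)=\Z_D\otimes\Z(w)$.

\begin{theorem}[\cite{KL}, \cite{Le}]\label{KL}
Over an infinite perfect field, the slice tower of a motivic spectrum is computed on sections by the homotopy coniveau tower. For the presheaf $U\mapsto K(D_U)$, the $w$-th layer of this tower is $\Z_D(w)[2w]$.
\end{theorem}

\begin{theorem}\label{BL}
\begin{enumerate}
\item {\rm(\cite{V})} On smooth varieties over a field, the motivic complex $\Z/2^n(w)$ is $\tau_{\le w}R\epsilon_*\mu_{2^n}^{\otimes w}$, where $\epsilon$ is the change from the \'etale to the Zariski topology.
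\item {\rm(Appendix A, \cite{KRS})} For a conic $Y$ over a field $E$, the map from $H^n(E,\Q_2/\Z_2(n-1))$ to $H^n_{\rm nr}(Y,\Q_2/\Z_2(n-1))$ is surjective.
\item {\rm(\cite{Sus})} For an algebraically closed field $\bar F$, the ring $\pi_*K(\bar F)^\wedge_2$ is $\Z_2[\beta]$, where $\beta$ is the Bott element of degree $2$.
\end{enumerate}
\end{theorem}

\section{The Rost kernel in exponent 2}

In this section and the next we assume that $F$ is infinite and perfect. This does not restrict Theorems \ref{A} and \ref{B}. Over a finite field they are classical. The perfect closure is a union of extensions of odd degree, and these reflect isometry \cite{BLe} and, by taking norms, membership in $F^{*2}\Nrd(A^*)$.

\subsection{The weight filtration}

\begin{lemma}\label{spec}
The map $L(D)\to K(D)^t$ is an equivalence. Moreover there is a motivic spectrum $\KK$ over $F$ with a $C_2$-action, whose sections over a smooth $U$ are $K(D_U)$ with the duality action. Its underlying motivic spectrum is a $\KGL$-module.
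\end{lemma}

\begin{proof}
For $D=F$ we use Theorem \ref{HLP} and the ring spectrum $\KK=\KGL$ with its duality action (\cite{RSO}, \cite{CHN}).

In general, by Merkurjev's theorem $D$ is Brauer equivalent to $C_0(q)$ for a quadratic form $q$ of odd dimension $2r+3$. Let $X$ be the projective quadric of $q$. Let $\mathcal B\subset\operatorname{Perf}(X)$ be generated by the exceptional collection $\mathcal O(-r),\dots,\mathcal O(r)$. It is admissible, with quotient $\operatorname{Perf}(D)$, compatibly with base change (\cite{Sw}, \cite{ABB}). Since $\mathcal B$ is stable under $\mathcal Hom(-,\mathcal O)$, the quotient inherits an $F$-linear duality. This duality sends the simple module $D$ to a shift of itself. By the Skolem--Noether theorem it is therefore a shift, say by $j$, of our fixed duality.

Both $L$ and $K^t$ satisfy localization and additivity (\S\S6--7, \cite{Sc}). As duality exchanges $\mathcal O(i)$ and $\mathcal O(-i)$, each takes the same value on $\mathcal B$ as on $F$. Theorem \ref{HLP} for $F$ and for $X$ now gives the first assertion.

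Pullback, and multiplication by $\mathcal O(i)$ for $1\le i\le r$, define an equivariant map
\[
\KGL\oplus\bigoplus_{i=1}^r(C_2)_+\otimes\KGL\longrightarrow\underline{\rm Hom}(X_+,\KGL).
\]
On sections over $U$ it is $K(\mathcal B_U)\to K(X\times U)$. We take for $\KK$ its cofiber tensored with $S^{j\,\sgn-j}$.
\end{proof}

Let $f_w$ and $s_w$ be the sections over $F$ of the effective cover $f_w\KK$ and of the slice $s_w\KK$. We have equivariant cofiber sequences $f_{w+1}\to f_w\to s_w$. By Theorem \ref{KL},
\[
f_0=K(D),\qquad s_0=K_0(D),\qquad s_w\simeq R\Gamma(F,\Z_D(w))[2w].
\]
The spectrum $f_w$ is $w$-connective, because $\Delta^n_F$ has no subvariety of codimension $\ge w$ when $n<w$. Hence $f_1=\tau_{\ge1}K(D)$ and $\pi_1s_1=K_1(D)$.

In even degrees the map $\pi_nL(D)\to\pi_ns_0^t=\Z/2$ is the rank modulo $2$, and in odd degrees both groups vanish. There are hermitian forms of rank one, and also skew-hermitian forms of rank one if $D\ne F$. So Lemma \ref{spec} gives
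\begin{equation}\label{odd}
\pi_0f_1^t\subset W^+(D),\qquad\pi_3f_1^t=0,\qquad\pi_1f_1^t=0\ \text{ if }D\ne F.
\end{equation}

\begin{lemma}\label{sign}
As a spectrum with $C_2$-action, $s_1$ is a complex of abelian groups on which the generator acts by $-1$.
\end{lemma}

\begin{proof}
The effective spectrum $s_0\KK$ has $\Z_D$ as its only homotopy sheaf in weight $0$. It therefore lies in the heart of the effective homotopy $t$-structure. On this heart the functor to sheaves is exact and conservative (Proposition 4, \cite{Ba}), hence faithful. So the connective cover of the endomorphism spectrum of $s_0\KK$ is the discrete ring $\operatorname{End}(\Z_D)=\Z$. By Bott periodicity the same holds for $s_1\KK$. Thus $s_1\KK$ is a $\Z$-module whose space of automorphisms is the discrete group $\{\pm1\}$, and $C_2$ acts through a sign. The sign is $-1$, as one sees on $K_1(\bar F)$.
\end{proof}

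\begin{lemma}\label{weights}
\begin{enumerate}
\item For $w\ge2$ the map $R\Gamma(F,\Z_D(w))\to R\Gamma(F,\Z(w))$ is a quasi-isomorphism.
\item The groups $H^2(F)$ and $H^3(F)$ are generated by corestrictions from finite extensions that split $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work with effective motives over $F$ with coefficients in $\Z_{(2)}$, and write $\Gamma$ for $R\Gamma(F,-)$. For a conic $Y$, consider the sequence $\Z(1)[2]\to M(Y)\to\Z$ given by the fundamental class and the structure map. Let $\Z_Y$ be the cone of the first map and $N_Y$ the cone of $\Z_Y\to\Z$. We claim that
\begin{equation}\label{conic}
\Gamma(N_Y\otimes M(2))=0\quad\text{for every effective motive }M.
\end{equation}
It suffices to take $M=M(U)$ with $U$ smooth and projective \cite{Bo}. By duality and the coniveau spectral sequence of $U$, it then suffices to show that $R\Gamma(E,N_Y(n))=0$ for a point $u\in U$, with $E=F(u)$ and $n=2+\dim u$. Here $\cd_2(E)\le n+1$. Since $N_Y$ dies over a quadratic extension, we may work modulo $2$. We must then show that
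\[
R\Gamma(E,\Z/2(n+1))\to R\Gamma(Y_E,\Z/2(n+1))\to R\Gamma(E,\Z/2(n))[-2]
\]
is an exact triangle. Its \'etale analogue is exact. By Theorem \ref{BL}(1), the cones of the three comparison maps are
\[
0,\qquad R\Gamma_{\rm Zar}(Y_E,\mathcal H^{n+2})[-n-2],\qquad H^{n+1}(E)[-n-3],
\]
where $\mathcal H^i=R^i\epsilon_*\Z/2$. The trace identifies $H^1(Y_E,\mathcal H^{n+2})=H^{n+3}_{\text{\'et}}(Y_E,\Z/2)$ with $H^{n+1}(E)$. The group $H^0(Y_E,\mathcal H^{n+2})$ embeds in $H^{n+2}_{\rm nr}(Y_E,\Q_2/\Z_2(n+1))$, which vanishes by Theorem \ref{BL}(2). This proves (\ref{conic}).

Write $[D]$ as a sum of quaternion classes with conics $Y_1,\dots,Y_r$, and let $Y=\prod Y_i$. Put $N=\Z/\Z_D$ and $\Gamma_w=\Gamma(N(w))[w]$. Every residue field of $Y$ splits $D$, so duality and coniveau give $\Gamma(M(Y)\otimes N(w))=0$. On the other hand $M(Y_i)$ is an extension of $\Z_{Y_i}$ by $\Z(1)[2]$, and for $w\ge2$ we may replace each $\Z_{Y_i}$ by $\Z$, by (\ref{conic}). The resulting filtration of the zero complex shows that $\Gamma_w$ is an iterated extension of complexes $\Gamma_{w+j}[j+1]$ with $j\ge1$. All the $\Gamma_w$ lie in cohomological degrees $\le0$. By induction on $i$, those with $w\ge2$ lie in degrees $\le-2i$ for every $i$. This proves (1).

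Take $M=\Z$ in (\ref{conic}). In degree $2$ it says that $K_2(F)/2$ is generated by norms from the closed points of the conic. Applying this successively to $Y_1,\dots,Y_r$ over finite extensions of $F$ proves (2) for $H^2$. In degree $3$ every corestriction is surjective, since $\cd_2(F)\le3$.
\end{proof}

\subsection{Tate spectra in weight at least 2}

Let $\cK_w$ be the $2$-completion of the hypercomplete \'etale sheaf on $\operatorname{Spec}F$ associated with $E\mapsto f_w\KK(E)$. Then $\cK_w/\cK_{w+1}=\Z_2(w)[2w]$, with $C_2$ acting by $(-1)^w$. Taking Tate spectra on sections, put
\[
\cS_w=(\cK_w/\cK_{w+1})^t\simeq\prod_{i\equiv w\ (2)}\Z/2\,[i],\qquad\cT_w=\cK_w^t=\lim_N\,(\cK_w/\cK_N)^t.
\]
The product decomposition is induced by a fixed decomposition of the Tate complex of $\Z$, with the trivial or the sign action.

\begin{lemma}\label{sheaves}
The homotopy sheaf $\pi_n\cT_w$ is $\Z/2$ for $n\equiv w\pmod4$, and is zero otherwise. Hence the sequences $0\to\pi_n\cT_w\to\pi_n\cS_w\to\pi_{n-1}\cT_{w+1}\to0$ are exact, and
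\[
\pi_n(\cT_w(F))=H^i(F),\qquad\text{where }0\le i\le3\text{ and }i\equiv w-n\pmod 4.
\]
\end{lemma}

\begin{proof}
Over $\bar F$ we have $\cK_w=\tau_{\ge2w}K(\bar F)^\wedge_2$. The inclusion of $B\mu_{2^\infty}$ in $K$-theory carries inversion to duality. After completion it gives an equivariant map $S^{1+\sgn}\to K(\bar F)^\wedge_2$ representing $\beta$. By Theorem \ref{BL}(3), multiplication by $\beta^w$ identifies $S^{w+w\,\sgn}\otimes\cK_0$ with $\cK_w$. So over $\bar F$ we get $\cT_w\simeq L(\bar F)[w]$, which has the stated homotopy groups.

Over $F$, the sheaf $(\cK_w/\cK_N)^t$ is a finite extension of the $\cS_j$. Its homotopy sheaves are thus finite, and its stalk is the corresponding spectrum over $\bar F$. In each degree these finite sheaves form a tower with finite limit, so the tower is pro-constant. As $\cd_2(F)$ is finite, the homotopy sheaves of $\cT_w$ are the limits of these towers. The last formula follows from the descent spectral sequence, which has four columns and one non-zero row in every four.
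\end{proof}

The description of the homotopy sheaves holds over any infinite perfect field of finite cohomological $2$-dimension. By Theorem \ref{BL}(3) it is compatible with extension of such fields.

\begin{proposition}\label{two}
\begin{enumerate}
\item The group $\pi_2f_2^t$ injects into the corresponding group over $\bar F$.
\item There is an exact sequence
\[
0\to\pi_1f_2^t\to H^1(F)\xrightarrow{\ d\ }H^3(F)\xrightarrow{\ \iota\ }\pi_0f_2^t\to H^2(F)\to0.
\]
Moreover $\pi_0f_3^t=H^3(F)$, and $\iota$ is induced by $f_3\to f_2$.
\item The map $d$ is the cup product with a class $\kappa_D\in H^2(F)$. If $\kappa_F$ is the class for the split algebra, then $\kappa_D-\kappa_F\in\{0,[D]\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{weights}(1) and Theorem \ref{BL}(1), the map from $(s_w)^\wedge_2$ to $R\Gamma_{\text{\'et}}(F,\Z_2(w))[2w]$ is an equivalence for $w\ge3$. For $w=2$ its cofiber is $B[1]$, where $B=\lim H^3(F,\mu_{2^n}^{\otimes2})$ has trivial action. Modulo $2$ this cofiber is $H^3(F)[1]$, so $B$ has no $2$-torsion and $B/2=H^3(F)$. Both towers have connectivity tending to infinity. Hence $f_3^t\simeq\cT_3(F)$, and there is a cofiber sequence
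\begin{equation}\label{tri}
f_2^t\to\cT_2(F)\to B[1]^t.
\end{equation}
The group $\pi_nB[1]^t$ is zero for $n$ even and is $H^3(F)$ for $n$ odd. The second map in (\ref{tri}) factors through $\cS_2(F)$. For $n$ odd,
\[
\pi_n(\cS_2(F))=H^1(F,\pi_{n+1}\cS_2)\oplus H^3(F,\pi_{n+3}\cS_2),
\]
and the map to $\pi_nB[1]^t$ is the second projection.

Since $\pi_6\cT_2\to\pi_6\cS_2$ is bijective, so is $\pi_3(\cT_2(F))\to\pi_3B[1]^t$. Therefore $\pi_2f_2^t$ injects into $\pi_2(\cT_2(F))=H^0(F)$, which proves (1).

The exact sequence in (2) is the homotopy sequence of (\ref{tri}). To identify $\iota$, map the cofiber sequence $f_3^t\to\cT_2(F)\to\cS_2(F)$ to (\ref{tri}). Its boundary map carries $H^3(F,\pi_4\cS_2)$ isomorphically onto $H^3(F,\pi_3\cT_3)=\pi_0f_3^t$, by Lemma \ref{sheaves}. This gives the last assertion of (2).

The map $d$ is induced by $\tau_{\ge2}\cT_2\to\cS_2\to\Z/2\,[4]$. This composite factors through $\tau_{\le4}\tau_{\ge2}\cT_2=\Z/2\,[2]$. A map of sheaves of spectra $\Z/2\,[2]\to\Z/2\,[4]$ has the form $a_0Sq^2+a_1Sq^1+a_2$ with $a_i\in H^i(F)$. On $H^1(F)$ it is the cup product with $\kappa_D=a_1\cup(-1)+a_2$. This class is compatible with extension of the base field. Over the perfect closure of the function field of the Severi--Brauer variety of $D$, hermitian Morita equivalence identifies the sheaves for $D$ with those for the split algebra. So $\kappa_D-\kappa_F$ dies over that field, and Amitsur's theorem gives (3).
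\end{proof}

\subsection{Weight 1}

\begin{proposition}\label{one}
The groups $\pi_ns_1$ vanish for $n\ge2$, and $\Nrd:K_1(D)\to F^*$ is injective. In particular $f_2=\tau_{\ge2}K(D)$.
\end{proposition}

\begin{proof}
By (\ref{odd}) the boundary map $\pi_3s_1^t\to\pi_2f_2^t$ is injective. By Proposition \ref{two}(1), the group $\pi_3s_1^t$ therefore injects into the corresponding group over $\bar F$. Lemma \ref{sign} gives
\[
\pi_3s_1^t\simeq\prod_{n\text{ odd}}{}_2(\pi_ns_1)\times\prod_{n\text{ even}}(\pi_ns_1)/2.
\]
Over $\bar F$ the spectrum $s_1$ is $\bar F^*[1]$. The map to it factors through $\tau_{\le1}s_1=K_1(D)[1]$, where it is the reduced norm. So the factors with $n\ge2$ vanish, and $SK_1(D)$ has no $2$-torsion. The group $SK_1(D)$ and the groups $\pi_ns_1$ with $n\ge2$ are killed by $\ind(D)$, the latter because $\Z/\Z_D$ is. As $\ind(D)$ is a power of $2$, they are all zero.
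\end{proof}

\noindent{\bf Proof of Theorem \ref{B}.}
Let $D$ be the division algebra in the class of $A$; for the moment we also allow $D=F$. By Proposition \ref{one}, $\pi_2s_1^t=K_1(D)/2$. Consider the commutative square of boundary maps
\[
\begin{array}{ccc}
K_1(D)/2&\longrightarrow&\pi_1f_2^t=\ker d\\
\downarrow&&\downarrow\\
\pi_2(\cS_1(F))&\longrightarrow&\pi_1(\cT_2(F))=H^1(F).
\end{array}
\]
By Lemma \ref{sheaves} the lower map is the projection onto $H^1(F,\pi_3\cS_1)$. The left map is induced by $\Nrd:K_1(D)\to F^*$ and the Kummer map. The composite therefore sends $x$ to $(\Nrd x)$.

For $D=F$ this shows that $d=0$. In general, Proposition \ref{two}(3) now shows that $d$ is either zero or the cup product with $[D]$. For $D\ne F$ the upper map is surjective, since $\pi_1f_1^t=0$. Thus $\ker d=F^{*2}\Nrd(D^*)/F^{*2}$, and this group contains every $(\lambda)$ with $(\lambda)\cup[D]=0$. The reverse inclusion follows from the projection formula. \qed

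\medskip
If $d=0$, the proof shows that $F^*\cup[D]=0$. So in all cases $d$ is the cup product with $[D]$. Writing $P(D)=\pi_0(\tau_{\ge2}K(D))^t$, we obtain an exact sequence
\begin{equation}\label{P}
0\to H^3(F)/(F^*\cup[D])\xrightarrow{\ \iota\ }P(D)\xrightarrow{\ y\mapsto\bar y\ }H^2(F)\to0.
\end{equation}

\section{Classification of hermitian forms}

We first identify (\ref{P}) for a split algebra.

\begin{lemma}\label{split}
Let $E/F$ be finite. The map $P(E)\to W(E)$ is injective with image $I^2E$. Under this identification $\bar y=e_2(y)$, and $y=\iota(e_3(y))$ for $y\in I^3E$.
\end{lemma}

\begin{proof}
We use the notation of the last section over $E$. The group $\pi_1f_1^t\simeq\pi_2s_0^t=\Z/2$ and the group $\pi_1s_1^t=\mu_2$ are the same as over $\bar F$. So the first maps onto the second, by Lemma \ref{sheaves}. Hence $P(E)$ injects into $\pi_0f_1^t=IE$.

By \S\ref{spectra}, the class $\langle1\rangle-\langle a\rangle\in\pi_0f_1^t$ maps to $a$ in $\pi_0s_1^t=E^*/E^{*2}$. It therefore maps to $(a)$ in $\pi_0(\cT_1(E))=H^1(E)$. The slice filtration of $\KGL$ and the descent spectral sequences are multiplicative. By the proof of Lemma \ref{sheaves}, the generator of $\pi_w\cT_w$ is the $w$-th power of the generator of $\pi_1\cT_1$. So a $w$-fold Pfister form lifts to an element of $\pi_0f_w^t$ whose image in $\pi_0(\cT_w(E))=H^w(E)$ is its symbol, for $w=2,3$. With Proposition \ref{two}(2), this gives $I^2E\subset P(E)$ and the two formulas. Since $e_2$ and $e_3$ are surjective, (\ref{P}) gives $P(E)=I^2E$.
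\end{proof}

\begin{lemma}\label{transfer}
Let $y\in P(D)$. Its image in $W^+(D)$ is represented by an oriented form $\eta$ with $\pf(\eta)=1$ and $c(\eta)=\bar y$. If $y=\iota(\alpha)$, then $R(\eta)=\alpha$ modulo $F^*\cup[D]$.
\end{lemma}

\begin{proof}
Let $E/F$ be a finite extension splitting $D$. Compose a hermitian Morita equivalence with the transfer along the trace of $E/F$. This gives a duality preserving functor $\Tr$ from $E$-vector spaces to $D$-modules, compatible with base change. Over $\bar F$ it is a sum of $[E:F]$ equivalences. So it induces the trace on the homotopy sheaves of $\cT_2$ and $\cS_2$. Hence it maps the sequence (\ref{P}) for $E$ to that for $D$, by corestriction on the outer terms. By Lemmas \ref{weights}(2) and \ref{split} we can write
\[
y=\sum\Tr_{E_i/F}(q_i),\qquad q_i\in I^2E_i,\qquad\bar y=\sum\cor e_2(q_i).
\]
If $y=\iota(\alpha)$ we can take $q_i\in I^3E_i$ with $\alpha=\sum\cor e_3(q_i)$.

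A class $q\in I^2E$ is given by a torsor under the split group $\SO_{2n}$, for $n$ large. The transfer $h_0$ of the hyperbolic form of dimension $2n$ is hyperbolic. The homomorphism $R_{E/F}(\SO_{2n})\to\SO(h_0)$ makes $\Tr(q)$ an oriented form. Its Pfaffian is trivial, because the map to the special linear group factors through $R_{E/F}(\SL_{2n})$. Over $\bar F$ the homomorphism is a block diagonal embedding. Its lift to the spin groups thus induces the norm $R_{E/F}(\mu_2)\to\mu_2$, and has Rost multiplier $1$ on each factor. Hence $c(\Tr q)=\cor e_2(q)$, and $R(\Tr q)=\cor e_3(q)$ for $q\in I^3E$ (Part 2, \S9, \cite{GMS}). We take for $\eta$ the orthogonal sum of the $\Tr(q_i)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{A}(2).}
First let $\xi$ be an oriented form with trivial $\pf$, $c$ and $R$. We show that its underlying form is hyperbolic. For $D=F$ this holds because $I^4F=0$, so assume $D\ne F$.

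Represent $\xi$ by a pair $(s,1)$. Then $\Nrd(s)=1$, so $s$ is trivial in $K_1(D)$ by Proposition \ref{one}. By \S\ref{spectra}, the Witt class of $\xi$ has trivial image in $\pi_0(\tau_{\le1}K(D))^t$. It therefore comes from some $y\in P(D)$. Let $\eta$ be as in Lemma \ref{transfer}. After adding hyperbolic planes, $\eta$ and $\xi$ are orientations of the same form.

\smallskip
\noindent{\bf Case 1: $\bar y=0$.} Then $y=\iota(\alpha)$, and $\alpha=R(\eta)=R(\xi)=0$ modulo $F^*\cup[D]$. By (\ref{P}), $y=0$.

\smallskip
\noindent{\bf Case 2: $\bar y\ne0$.} Then $\eta$ and $\xi$ are opposite orientations. Hence $\bar y=[D]$, and $-1\in\Nrd(D^*)$ because both Pfaffians are trivial. So $\pi_1s_1^t={}_2K_1(D)$ has order $2$, by Proposition \ref{one}. By (\ref{odd}) this group injects into $P(D)$. We obtain a non-zero $y_0\in P(D)$ with trivial image in $W^+(D)$. By Lemma \ref{transfer}, $\bar y_0$ is the Clifford invariant of an orientation of a hyperbolic form, so it is $0$ or $[D]$. If it were $0$, the argument of Case 1 would give $y_0=0$. Thus $\bar y_0=[D]$, and replacing $y$ by $y+y_0$ brings us to Case 1.

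\smallskip
Now let $\xi$ be as in the theorem. Let $\sigma$ be adjoint to $h$, and let $h'$ be the twist of $h$ by $\xi$. The embedding $\Spin(h)\to\Spin(h\perp-h)$ has Rost multiplier $1$. It carries $\xi$ to an orientation of $h'\perp-h$ with trivial invariants. Hence $h'\simeq h$. So the image of $\xi$ in $H^1(F,\SO(h))$ is the class of $(1,1)$ or of $(1,-1)$. The second class is trivial if $A$ is split. Otherwise its obstruction to lifting to $\Spin(h)$ is $[A]\ne0$, so it is not the image of $\xi$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{A}(1).}
By twisting, it suffices to show that the kernel is trivial for every $\sigma$. Let $\sigma$ be adjoint to a skew-hermitian form $h$. An element of the kernel is represented by $h_s$ with $\operatorname{Nrp}_\sigma(s)=1$. Then $\Nrd(s)=1$, so $s$ is trivial in $K_1(D)$.

For a spectrum $X$ with $C_2$-action, let $V(X)$ be the fiber of $X^h\to X$. Thus $V(X)=(X\otimes S^{-\sgn})^h$. Let $K^-=K(D)\otimes S^{2\,\sgn-2}$ be $K$-theory with the skew-hermitian duality. The two forms $h_s$ and $h$ on the same module define a class $v\in\pi_0V(K^-)$. Its image in $\pi_0(K^-)^t=W^-(D)$ is $h_s-h$.

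The spectrum $\tau_{\le1}K^-\otimes S^{-\sgn}$ has no homotopy in positive degrees. So $\pi_1V(\tau_{\le1}K^-)=0$ and $\pi_0V(\tau_{\le1}K^-)\subset K_1(D)$. The image of $v$ in the latter group is the class of $s$, which is trivial. Hence $v$ lies in the subgroup $\pi_0V(\tau_{\ge2}K^-)$ of $\pi_0V(K^-)$. Since $\tau_{\ge2}K^-\otimes S^{-\sgn}$ is $1$-connective, so are its homotopy orbits, and
\[
\pi_0V(\tau_{\ge2}K^-)=\pi_0(\tau_{\ge2}K^-)^t=\pi_2f_2^t.
\]
By Proposition \ref{two}(1), it suffices to show that $v$ vanishes over $\bar F$. There $s=\sigma(g)g$ with $\det g=\operatorname{Nrp}_\sigma(s)=1$. The class $v$ is then, up to sign, the image of $g$ under the boundary map $K_1(\bar F)\to\pi_0V(K^-)$, and so it is zero. Thus $h_s=h$ in $W^-(D)$, and $h_s\simeq h$ by Witt cancellation. \qed

\section{Adjoint groups of type ${}^2A_n$ and $C_n$}

From now on $F$ need not be perfect. The next lemma takes the place of a bound on the $u$-invariant.

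\begin{lemma}\label{tower}
Let $\varphi:F^*\to\Z/2$ be a non-zero homomorphism and $F_0\subset F$ a countable subfield. There is a tower of finite extensions $F=E_0\subset E_1\subset\cdots$ such that $\varphi\circ N_{E_i/F}\ne0$ for all $i$, and $\bigcup E_i$ contains a perfect field $F_\infty\supset F_0$ with $\cd(F_\infty)\le2$. If $F$ satisfies {\rm(S)}, we can also arrange that every algebra of exponent $2$ over $F_\infty$ has index $2$.
\end{lemma}

\begin{proof}
Call a finite extension $E/F$ \emph{good} if $\varphi(N_{E/F}x)\ne0$ for some $x\in E^*$. Such an $x$ is not a square. An extension of odd degree of a good field is good.

Let $\pi=\langle1\rangle\perp\pi'$ be an anisotropic $3$-fold Pfister form over a good field $E$. Since $I^4E=0$, we can write $x=a^2+\pi'(v)$, and $\pi'(v)\ne0$. So $x$ is a norm from $E(\sqrt{-\pi'(v)})$. This field is good and splits $\pi$.

Assume (S), and let $q$ be an anisotropic Albert form over $E$. The $12$-dimensional form $\langle1,-x\rangle\otimes q\in I^3E$ is Witt equivalent to a $3$-fold Pfister form, so it is isotropic. Thus $x=q(v)/q(w)$ with $v,w$ linearly independent. Then $x$ is a norm from the quadratic extension over which the plane spanned by $v,w$ becomes isotropic. This extension is good.

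A diagonal enumeration now gives a tower of good fields $E_i$ and a countable subfield $F_\infty\supset F_0$ of their union with the following properties. Every polynomial of odd degree over $F_\infty$ has a root in $F_\infty$, every $3$-fold Pfister form over $F_\infty$ is split, and under (S) every Albert form over $F_\infty$ is isotropic. Then $F_\infty$ is perfect, its absolute Galois group is a pro-$2$ group, and $H^3(F_\infty)=0$. Hence $\cd(F_\infty)\le2$. The last assertion follows from the theorems of Albert and Merkurjev.
\end{proof}

\begin{corollary}\label{hyp}
Let $(A,\sigma)$ be symplectic, or unitary with trivial discriminant, or orthogonal with trivial discriminant and a split component of the Clifford algebra. If the associated hermitian form has even rank, then
\[
F^*=F^{*2}\Hyp(A,\sigma),
\]
so that the adjoint group has trivial R-equivalence over $F$. Under {\rm(S)}, the same holds for such involutions of the first kind, in any rank, when $4$ divides $\deg A$.
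\end{corollary}

\begin{proof}
Otherwise some non-zero $\varphi:F^*\to\Z/2$ kills $\Hyp(A,\sigma)$. Choose a countable $F_0$ over which $(A,\sigma)$ is defined and satisfies the hypotheses, and apply Lemma \ref{tower}. Over $F_\infty$ the rank is even in all cases. So $\sigma$ is hyperbolic over $F_\infty$, by Theorem \ref{BP}; if the center of a unitary involution splits there, this is automatic. Then $\sigma$ is hyperbolic over some $E_i$, which contradicts $\varphi\circ N_{E_i/F}\ne0$.
\end{proof}

The next statement extends Proposition 4.1 of \cite{PS2}, and is deduced in the same way.

\begin{proposition}\label{unitary}
Let $(A,\sigma)$ be adjoint to a hermitian form $h$ of even rank over a division algebra with an $F(\sqrt\delta)/F$-involution. Let $G$ be its adjoint group and $Q=(\delta,\disc h)$. Then $G(F)/R\simeq G_+(A,\sigma)\cup[Q]\subset H^3(F)$.
\end{proposition}

\begin{proof}
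If $h$ is hyperbolic over $E$, then $E$ splits $Q$. Conversely, let $E/F$ be finite and split $Q$. Either $\sqrt\delta\in E$ or $h_E$ has trivial discriminant, so $N_{E/F}(E^*)\subset F^{*2}\Hyp(A,\sigma)$ by Corollary \ref{hyp}. Hence $NK^*\cdot\Hyp(A,\sigma)=\Nrd(Q^*)$. This group is the kernel of $\lambda\mapsto(\lambda)\cup[Q]$, and Theorem \ref{Mer} applies.
\end{proof}

\section{Adjoint groups of type $D_n$}

\noindent{\bf Proof of Theorem \ref{C}.}
Since $4$ divides $\deg A$, we have $2[C]=0$ and $\cor[C]=[A]$ (9.14, \cite{KMRT}). Write $N=N_{Z/F}$ and put
\[
\Lambda_0=\{z\in Z^*:(z)\cup[C]=0\},\qquad\Lambda=\{z\in Z^*:\cor((z)\cup[C])\in F^*\cup[A]\}.
\]
The homology of the complex in the theorem is $\Lambda/F^*\Lambda_0$.

\smallskip
\noindent{\bf Step 1: $F^{*2}\Hyp(A,\sigma)=F^{*2}N(\Lambda_0)$.}
If $\sigma$ is hyperbolic over a finite extension $E$, then $E$ is a $Z$-algebra splitting $C$ (8.31, \cite{KMRT}). Conversely, for any finite extension $E$ which is a $Z$-algebra splitting $C$, Corollary \ref{hyp} gives $N_{E/F}(E^*)\subset F^{*2}\Hyp(A,\sigma)$. Hence $F^{*2}\Hyp(A,\sigma)=F^{*2}N(\Nrd C^*)$. By Theorem \ref{B} over $Z$, or over its two factors, $Z^{*2}\Nrd(C^*)=\Lambda_0$.

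\smallskip
\noindent{\bf Step 2: $G_+(A,\sigma)=F^{*2}N(\Lambda)$.}
The group $G_+(A,\sigma)/F^{*2}$ is the kernel of $H^1(F,\mu_2)\to H^1(F,\SO(A,\sigma))$. The map between the centers of $\Spin(A,\sigma)$ and $\SO(A,\sigma)$ is $N$. Let $\xi_z$ be the $\Spin(A,\sigma)$-torsor defined by $z\in Z^*$.

The boundary of an element of $\PGO_+(A,\sigma)(F)$ is a class $z$ such that $\xi_z$ is trivial and $N(z)$ is the multiplier modulo squares. By Theorem \ref{center}, $z\in\Lambda$.

Conversely let $z\in\Lambda$. The Rost invariant of $\xi_z$ lies in $F^*\cup[A]$. The image of $\xi_z$ in $F^*/\Nrd(A^*)$ is $N(z)^{2m}$. This is trivial in even rank, since then $\ind(A)$ divides $2m$. Under (S), Lemma \ref{tower} shows that $F^*$ is generated by squares and by norms from fields over which $A$ has index $\le2$. So again every $2m$-th power is a reduced norm. By Theorem \ref{A}(2), $\xi_z$ becomes trivial in $H^1(F,\SO(A,\sigma))$. That is, $N(z)\in G_+(A,\sigma)$.

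\smallskip
By Theorem \ref{Mer} and the two steps, $N$ maps $\Lambda$ onto $\PGO_+(A,\sigma)(F)/R$. By Hilbert's Theorem 90, the elements of $Z^*$ with square norm form the group $F^*Z^{*2}$. So the kernel is $F^*\Lambda_0$, which proves the formula.

If the discriminant is trivial, then $C=C_+\times C_-$ and $[A]=[C_+]+[C_-]$. Modifying $z$ by $F^*$, we may assume that $\cor((z)\cup[C])=0$. The formula becomes
\begin{equation}\label{inner}
\PGO_+(A,\sigma)(F)/R\ \simeq\ \frac{(F^*\cup[C_+])\cap(F^*\cup[C_-])}{\{(\lambda)\cup[C_+]\ :\ (\lambda)\cup[C_+]=(\lambda)\cup[C_-]\}}.
\end{equation}
For $q\in I^2F$, the quotient in Theorem \ref{Mer} depends only on the Witt class of $q$. So we may assume that $\dim q=4m\ge8$. Then $[C_+]=[C_-]$, and (\ref{inner}) is trivial. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{D}.}
These fields have $\cd_2=3$ and satisfy (S). For curves over totally imaginary number fields this is a theorem of Suresh \cite{Su}. In the other cases every finite extension has $u$-invariant at most $8$, by \cite{Lp} and by the $C_3$ property.

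Choose a regular affine model $U$ of $F$ on which $2$ is invertible. It is a smooth curve over a ring of $S$-integers, a smooth curve over the $p$-adic field, or a smooth surface. Shrinking $U$, we may assume that $G$ has good reduction on $U$. Since $\operatorname{Pic}(U)/2$ is finite, we may also assume that it is zero. For every finite \'etale $U'\to U$, the group $H^3_{\rm nr}(U')$ of classes with no residue in codimension one is finite. In the $p$-adic case it is a quotient of $H^3_{\text{\'et}}(U',\Z/2)$. For the other cases see \cite{CRR}.

In type ${}^2A_n$, let $\lambda$ be a multiplier with odd valuation at a point $v$ of codimension one. Then the residue form at $v$ is hyperbolic, so $Q$ splits over the residue field. Hence $(\lambda)\cup[Q]\in H^3_{\rm nr}(U)$ for every multiplier $\lambda$, and we conclude by Proposition \ref{unitary}.

In type $D_{2m}$, let $U'\to U$ be the double cover given by $Z$. Represent a class of $\Lambda/F^*\Lambda_0$ by $z$ with $\cor((z)\cup[C])=0$. Choose $\lambda\in F^*$ whose valuation is odd exactly at those $v$ such that $z$ has odd valuation at all points above $v$. Then $z/\lambda$ has even valuation above $v$, unless $v$ splits and $z$ has odd valuation at just one point $v'$ above it. In that case the residue of $(z/\lambda)\cup[C]$ at $v'$ equals the residue of $\cor((z)\cup[C])$ at $v$, which is zero. So $(z/\lambda)\cup[C]\in H^3_{\rm nr}(U')$. By Theorem \ref{C}, $G(F)/R$ is a subquotient of this finite group. \qed

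\begin{example}\label{ex}
Let $F=\Q_p(t)$ with $p\ne2$, and let $u\in\Z_p^*$ be a non-square. Put
\[
\gamma_+=(u,t),\qquad\gamma_-=(t,p)+(u,t-1).
\]
Let $D$ be the division algebra of class $\gamma_++\gamma_-\ne0$. Write $\gamma_+$ as a sum of corestrictions from splitting fields of $D$, and form the corresponding transfer as in Lemma \ref{transfer}. This gives a hermitian form over $D$ of even rank and trivial discriminant with $[C_\pm]=\gamma_\pm$. Let $G$ be its adjoint group.

Since $(u,u)=0$, the class $\alpha=(u)\cup(t)\cup(p)$ equals both $(p)\cup\gamma_+$ and $(u)\cup\gamma_-$. Suppose that $\alpha=(\lambda)\cup\gamma_+=(\lambda)\cup\gamma_-$. Take residues for the Gauss valuation, whose residue field is $\mathbb F_p(t)$. The residue of $\alpha$ is $(u,t)\ne0$. So the first equality gives $\lambda=pw$ modulo squares, with $w$ a unit. The second then gives
\[
(u,t)=(-w,t)+(u,t-1)\quad\text{over }\mathbb F_p(t).
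\]
Thus $(u,t-1)$ splits over $\mathbb F_p(\sqrt t)$. This is false, since it has residue $u$ at $\sqrt t=1$. By (\ref{inner}), $G(F)/R\ne(1)$. Hence $G$ is a non-rational adjoint group of type ${}^1D_{2m}$ over $\Q_p(t)$.
\end{example}

\end{document}
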